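\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Notation}[Theorem]{Notation}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sEnd}{\mathcal{E}nd}
\newcommand{\RG}{\mathrm{R}\Gamma}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\fmod}{mod}
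\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Tilting bundles on nonprojective crepant resolutions]{Tilting bundles, perfect matchings,\\ and nonprojective crepant resolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A noncommutative crepant resolution (NCCR) of a Gorenstein threefold is known to come from a tilting bundle on its moduli spaces of stable modules, and these are projective over the threefold.
We show that it comes from a tilting bundle on every crepant resolution, projective or not.
More generally, it lifts to a derived equivalent sheaf of NCCRs on every crepant partial resolution.
It follows that every crepant resolution of a three-dimensional Gorenstein quotient carries a flat family of $G$-constellations inducing the derived McKay correspondence, and that every triangulation of the polygon of a cancellative dimer algebra is realized by perfect matchings.
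The proofs use no stability parameter. Instead we select one lattice along each exceptional divisor, generalizing the selection of a set of perfect matchings.
\end{abstract}

\maketitle

\section{Introduction}

Fix an algebraically closed field $k$ and a finitely generated normal Gorenstein $k$-domain $R$ of dimension three, and put $X = \Spec R$.
A \textit{noncommutative crepant resolution} (NCCR) of $R$ is an algebra $A = \End_R(M)$, with $M \neq 0$ reflexive, that has finite global dimension and is maximal Cohen--Macaulay (CM) over $R$ \cite{V2}.

A \textit{crepant model} of $X$ is a proper birational morphism $\pi: Y \to X$ such that $Y$ is a normal Gorenstein variety, $\omega_Y \cong \pi^*\omega_X$, and $Y$ has rational singularities in codimension two.\footnote{If $\operatorname{char} k = 0$ and $R$ has an NCCR, then $X$ has rational singularities \cite{SV}. In that case every proper birational morphism from a normal variety with $K_Y = \pi^*K_X$ is a crepant model.}
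It is a \textit{crepant resolution} if $Y$ is smooth.
We do not require $\pi$ to be projective.
A vector bundle $T$ on $Y$ is \textit{tilting} if $\Ext^i(T,T) = 0$ for $i > 0$ and $\RHom(T,-)$ is an equivalence from $D^b(\coh Y)$ to $D^b(\fmod \End T)$.

The endomorphism ring of a tilting bundle on a crepant resolution is an NCCR \cite{V2, IW2}.
Results in the converse direction have rested on geometric invariant theory.
Bridgeland, King and Reid \cite{BKR} and Van den Bergh \cite{V2} showed that suitable moduli spaces of stable $A$-modules are crepant resolutions with tilting tautological bundle.
Every \textit{projective} crepant resolution is such a moduli space when $X = \mathbb{C}^3/G$ with $G$ abelian \cite{CI}, when $A$ is a dimer algebra \cite{IU2}, when $X$ is compound Du Val \cite{W}, and when $X = \mathbb{C}^3/G$ with $G$ arbitrary \cite{Y}.
For morphisms with one-dimensional fibres, see also \cite{V1, T}.

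These methods cannot reach nonprojective resolutions, which already occur for abelian quotients.
A toric crepant resolution is given by a unimodular triangulation of a polygon, and it is projective only if the triangulation is regular.
Logvinenko \cite{Lo} found the first example of a nonprojective crepant resolution of some $\mathbb{C}^3/G$ on which a family of $G$-constellations induces a derived equivalence.
\v{S}penko and Van den Bergh \cite[Appendix C]{SV2} pointed out that the known converse needs projectivity, and removed this hypothesis for some particular triangulations.
To our knowledge the general case has remained open, even for abelian $G$.

This article answers three questions.
\begin{itemize}
 \item \textit{Does a given NCCR come from a tilting bundle on every crepant resolution?}
 \item \textit{What becomes of an NCCR on a crepant model that is still singular?}
 \item \textit{Which subdivisions of the polygon of a dimer algebra are realized by its perfect matchings?}
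\end{itemize}

Our approach has a parallel in Beil's work on dimer algebras \cite{Be}.
There one selects a set $\mathcal{P}_0$ of perfect matchings, and labels each arrow by the product of the selected matchings that contain it.
The resulting map to a matrix ring over $k[\mathcal{P}_0]$ controls the algebra, and the arrows with trivial label are the ones that get contracted, or Higgsed.
No stability parameter is involved.

We work with an arbitrary NCCR.
The role of a perfect matching is played by an $A$-stable lattice over the local ring of an exceptional divisor, and we select one lattice for each divisor.
The selection rule is a maximality condition which uses a separate polarization on each divisor.
These polarizations need not be compatible, and this is why $Y$ need not be projective.

\begin{Theorem} \label{main} (Theorems \ref{vanishing} and \ref{equivalence}.)
Let $A = \End_R(M)$ be an NCCR, and let $\pi: Y \to X$ be any crepant model.
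There is a reflexive sheaf $T$ on $Y$, with $\Gamma(Y,T) = M$, such that $\cA := \sEnd_Y(T)$ has the following properties.
\begin{enumerate}
 \item $\Gamma(Y,\cA) = A$, and $H^i(Y,\cA) = 0$ for $i > 0$.
 \item For each closed point $y \in Y$, the stalk $\cA_y$ is an NCCR of $\cO_{Y,y}$. Furthermore,
 $$\RG: D^b(\coh \cA) \to D^b(\fmod A)$$
 is an equivalence.
 \item If $Y$ is smooth, then $T$ is a tilting bundle with $\End_Y(T) = A$.
\end{enumerate}
\end{Theorem}

Thus a tilting bundle on one crepant resolution yields a tilting bundle, with the same endomorphism ring, on all of them.
Corollary \ref{mckay} applies the theorem to the McKay correspondence.
Theorem \ref{dimer} applies it to dimer algebras, where the lattices are perfect matchings and every subdivision is realized.
The analogue of Theorem \ref{main} in dimension four is false (Remark \ref{four}).

\section{Preliminaries}

In Sections 2--5, $\pi: Y \to X$ is a crepant model and $K$ is the function field of $X$.
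The fibres of $\pi$ are connected and have dimension at most two.
Since $X$ is normal, $\pi$ is an isomorphism over an open set $X_1 \subseteq X$ whose complement has codimension at least two.

An open set $Y^\circ \subseteq Y$ is \textit{cofinite} if its complement is a finite set of closed points.
A reflexive sheaf on $Y$ is CM on some cofinite open set, and a reflexive sheaf on a cofinite open set extends uniquely to a reflexive sheaf on $Y$.
Rational surface singularities have finite class groups \cite[Proposition 17.1]{L1}.
Hence each Weil divisor on $Y$ has a multiple that is Cartier on a cofinite open set.

\subsection{Duality}

Crepancy gives $\pi^!\cO_X \cong \cO_Y$.
So for $F \in D^b(\coh Y)$, Grothendieck duality reads
\begin{equation} \label{duality}
\RHom_Y(F,\cO_Y) \cong \RHom_R(\RG(Y,F),R).
\end{equation}
Let $\p \subset R$ be a prime of height $d$, and let $E$ be the closed fibre of $Y_\p := Y \times_X \Spec R_\p$.
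Combining (\ref{duality}) with local duality over $R_\p$, we obtain
\begin{equation} \label{local duality}
\Ext^{d-i}_E(F,\cO_{Y_\p}) \ \text{ is the Matlis dual of } \ H^i(Y_\p,F).
\end{equation}
Here $\Ext_E$ denotes Ext with supports in $E$.

\subsection{Degrees on contracted divisors}

\begin{Notation}
Let $D_1, \ldots, D_s$ be the prime divisors of $Y$ that $\pi$ maps to points, and let $\eta_p$ be the generic point of $D_p$.
Put $Y_0 := Y \setminus \cup_p D_p$, with inclusion $j: Y_0 \to Y$.
Each $D_p$ is a proper surface.
Fix a resolution $\nu_p: \tilde{D}_p \to D_p$, so that $\tilde{D}_p$ is smooth and projective.
An integral curve in $\tilde{D}_p$ is \textit{exceptional} if $\nu_p$ maps it to a point.
\end{Notation}

\begin{Lemma}
There is a $\mathbb{Q}$-divisor $h_p$ on $\tilde{D}_p$ that has degree zero on the exceptional curves and positive degree on all other integral curves.
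\end{Lemma}

\begin{proof}
Let $h$ be ample.
The exceptional curves $C_i$ have negative definite intersection matrix \cite{Mu}.
So there is a unique $C = \sum c_iC_i$ with $(h+C) \cdot C_i = 0$ for all $i$.
It is effective, since $C \cdot C_i < 0$ for all $i$.
Take $h_p = h + C$.
\end{proof}

Fix such an $h_p$ for each $p$. No relation between these choices is assumed.

Let $Y^\circ$ be cofinite.
The complement of $\nu_p^{-1}(Y^\circ)$ consists of points and exceptional curves.
Thus each coherent sheaf $\cQ$ on $\nu_p^{-1}(Y^\circ)$ has a well-defined degree
$$\deg_p \cQ := c_1(\cQ) \cdot h_p.$$
This degree is additive on short exact sequences, is nonnegative on torsion sheaves, and does not change when $Y^\circ$ shrinks.

For a Weil divisor $B$ on $Y$, choose $m \geq 1$ such that $mB$ is Cartier on a cofinite open set, and put
$$\delta_p(B) := \tfrac{1}{m} \deg_p \nu_p^*\cO(mB).$$
Then $\delta_p$ is additive and vanishes on principal divisors. We extend it linearly to real divisors.
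If $B \neq D_p$ is a prime divisor, then $\delta_p(B) \geq 0$, and the inequality is strict when $B \cap D_p$ contains a curve.

The next lemma is a maximum principle.

\begin{Lemma} \label{maximum}
Let $c_1, \ldots, c_s \in \mathbb{R}$.
Only finitely many effective integral divisors $Z = \sum z_pD_p$ satisfy $\delta_p(Z) \geq c_p$ for all $p$.
\end{Lemma}

\begin{proof}
Suppose there are infinitely many.
After rescaling and passing to a limit, we obtain a nonzero effective real divisor $Z = \sum z_pD_p$ with $\delta_p(Z) \geq 0$ for all $p$.

Choose a nonzero $f \in R$ that vanishes at all the points $\pi(D_p)$, and let $a_p > 0$ be its order along $D_p$.
Put
$$t := \max_p z_p/a_p > 0, \qquad P := \{ p \ | \ z_p = ta_p \}, \qquad B := t \dv(f) - Z.$$
Then $B$ is effective.
The support of $\dv(f)$ is the union of $W_1 := \cup_{p \in P} D_p$ and $W_2 := \operatorname{Supp} B$, and these two sets have no common component.

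For $p \in P$ we have $\delta_p(B) = -\delta_p(Z) \leq 0$.
So no component of $B$ meets $D_p$ in a curve, and $W_1 \cap W_2$ is finite.
But $\dv(f)$ is a Cohen--Macaulay surface, so the punctured spectrum of each of its local rings at a closed point is connected \cite{H}.
Therefore $W_1 \cap W_2 = \emptyset$.

Let $x \in \pi(W_1)$.
The fibre $\pi^{-1}(x)$ is connected, lies in $W_1 \cup W_2$, and meets $W_1$. Hence $x \notin \pi(W_2)$.
On the other hand, $\pi(W_2)$ is closed and contains all but finitely many points of the zero locus of $f$ in $X$.
This locus has pure dimension two and contains $x$.
Thus $x \in \pi(W_2)$, a contradiction.
\end{proof}

\section{Maximal lattices}

In this section we lift every reflexive $R$-module to $Y$, functorially.

\begin{Definition}
A coherent sheaf $F$ on a cofinite open set is \textit{nonnegative} if $\deg_p \cQ \geq 0$ for every $p$ and every coherent quotient $\cQ$ of $\nu_p^*F$.
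\end{Definition}

A quotient defined on a smaller open set extends to a quotient on a larger one.
So nonnegativity is unaffected by removing finitely many points.

\begin{Lemma} \label{closure} \
\begin{enumerate}
 \item $\cO_Y$ is nonnegative.
 \item If $F' \to F \to F'' \to 0$ is exact and $F'$, $F''$ are nonnegative, then so is $F$.
 \item If $F' \to F$ is surjective at each $\eta_p$ and $F'$ is nonnegative, then so is $F$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) A proper quotient of $\cO_{\tilde{D}_p}$ is torsion.

(2), (3) Let $\cQ$ be a quotient of $\nu_p^*F$, and let $\cQ' \subseteq \cQ$ be the image of $\nu_p^*F'$.
Then $\deg_p \cQ' \geq 0$.
The sheaf $\cQ/\cQ'$ is a quotient of $\nu_p^*F''$ in case (2), and is torsion in case (3).
In both cases its degree is nonnegative.
\end{proof}

\begin{Definition}
Let $M$ be a reflexive $R$-module.
Regard the reflexive hull $F(M) := (\pi^*M)^{\vee\vee}$ as a subsheaf of the constant sheaf $M \otimes K$.
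An \textit{extension} of $M$ is a coherent reflexive subsheaf $F \subset M \otimes K$ that contains $F(M)$ and equals $F(M)$ on $Y_0$.
\end{Definition}

Reflexive subsheaves are determined by their stalks in codimension one.
So an extension amounts to a choice, for each $p$, of an $\cO_{Y,\eta_p}$-lattice $F_{\eta_p} \subset M \otimes K$ containing $F(M)_{\eta_p}$.
Every extension has $\Gamma(Y,F) = M$, because
$$M \subseteq \Gamma(Y,F) \subseteq \Gamma(\pi^{-1}(X_1),F) = M.$$

\begin{Proposition} \label{greatest}
Each reflexive $R$-module $M$ has a nonnegative extension $T(M)$ that contains all the others.
\end{Proposition}

\begin{proof}
(i) Generators of $M$ give a map $\cO_Y^n \to F(M)$ that is surjective in codimension one.
So $F(M)$ is nonnegative by Lemma \ref{closure}.
By the same lemma, if $F$ and $F'$ are nonnegative extensions, then so is $(F+F')^{\vee\vee}$.

(ii) Let $F$ be a nonnegative extension, and let $z_p$ be the length of $F_{\eta_p}/F(M)_{\eta_p}$.
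We claim that $\sum z_p$ is bounded independently of $F$.

Let $r$ be the rank of $M$, and write $(\wedge^r F(M))^{\vee\vee} = \cO(B_0)$.
Then $(\wedge^r F)^{\vee\vee} = \cO(B)$, where $B = B_0 + Z$ and $Z = \sum z_pD_p$.
Choose $m \geq 1$ such that $mB$ is Cartier on a cofinite open set, and work on this set.

The natural map $(\wedge^r F)^{\otimes m} \to \cO(mB)$ is an isomorphism at $\eta_p$.
Let $\cQ$ be the quotient of $\nu_p^*F$ by its torsion.
Pulling the map back along $\nu_p$ gives a nonzero map
$$(\det \cQ)^{\otimes m} \to \nu_p^*\cO(mB)$$
away from the finitely many points where $\cQ$ is not locally free.
Consequently,
$$0 \leq \deg_p \cQ \leq \delta_p(B) = \delta_p(B_0) + \delta_p(Z).$$
The claim follows from Lemma \ref{maximum}.

(iii) Choose $F$ with $\sum z_p$ maximal.
For any nonnegative extension $F'$, the sheaf $(F+F')^{\vee\vee}$ then has the same lattices as $F$, by (i).
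Therefore $F' \subseteq F$.
\end{proof}

Denote by
$$\cK(M) := j_*j^*T(M)/T(M)$$
the sheaf of polar parts of $T(M)$ along the divisors $D_p$.
Maximality will be used through the following lemma.

\begin{Lemma} \label{key}
If $G$ is a nonnegative sheaf on a cofinite open set $Y^\circ$, then
$$\Hom_{Y^\circ}(G,\cK(M)) = 0.$$
\end{Lemma}

\begin{proof}
The image of such a map has the form $F/T(M)$, where $F$ is a coherent sheaf on $Y^\circ$ with $T(M) \subseteq F \subseteq j_*j^*T(M)$.
By Lemma \ref{closure}, the sheaves $F/T(M)$, $F$, and $F^{\vee\vee}$ are nonnegative in turn.
Thus the reflexive sheaf on $Y$ that extends $F^{\vee\vee}$ is a nonnegative extension of $M$.
It lies in $T(M)$ by Proposition \ref{greatest}, and so $F = T(M)$.
\end{proof}

\begin{Corollary} \label{functor}
For reflexive $R$-modules $M$ and $N$,
$$\Hom_Y(T(M),T(N)) = \Hom_R(M,N).$$
In particular, $T$ is an additive functor, and the lattices of $T(M)$ are stable under $\End_R(M)$.
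\end{Corollary}

\begin{proof}
A map $M \to N$ induces a map $F(M) \to F(N)$, and hence a map $T(M) \to j_*j^*T(N)$.
Its composition with the projection to $\cK(N)$ vanishes by Lemma \ref{key}, so it lands in $T(N)$.
Taking global sections gives the inverse correspondence.
\end{proof}

\begin{Remark} \label{local}
Whether an extension satisfies the degree condition at $D_p$ depends only on its lattices along the divisors in the same fibre as $D_p$.
Hence the construction of $T(M)$ commutes with restriction to affine open subsets of $X$.
\end{Remark}

\begin{Remark}
Several parts of this construction have precedents.
In dimension two, the sheaves $F(M)$ are the full sheaves of Artin and Verdier \cite{AV} and Esnault \cite{E}, and Lemma \ref{surface} below is essentially their argument.
Changing a lattice along a divisor to improve slopes goes back to Langton \cite{La}.
Twists along compact divisors are the main tool of Craw and Ishii \cite{CI}, who reach them by varying a stability parameter.
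The convex induction of \cite{SV2} extends line bundles over toric divisors one at a time.
Here all divisors are treated at once, and only an inequality is imposed on each.
\end{Remark}

\section{Cohomology of the lifts}

Fix reflexive $R$-modules $M$ and $N$, and consider the reflexive sheaf
$$\cH := \sHom_Y(T(M),T(N)).$$
By Corollary \ref{functor}, $\Gamma(Y,\cH) = \Hom_R(M,N)$.

\begin{Lemma} \label{surface}
For $i > 0$, the $R$-module $H^i(Y,\cH)$ has finite length.
\end{Lemma}

\begin{proof}
It suffices to show that $H^i(Y_\p,\cH) = 0$ for each prime $\p$ of height two.
We work on the normal surface $Y_\p$, with closed fibre $E$.
There $T(M) = F(M)$ and $T(N) = F(N)$.

Since $\dim E \leq 1$, we have $H^i = 0$ for $i \geq 2$.
Consequently, if $H^1(G') = 0$ and $G' \to G$ has cokernel of finite length, then $H^1(G) = 0$.
Furthermore, $H^1(\cO) = H^1(\omega) = 0$ by Lipman's form of Grauert--Riemenschneider vanishing, which holds for normal surfaces in any characteristic \cite[Theorem 2.3]{L2}.

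Put $F := F(M)$.
There is a map $\cO^n \to F$ with cokernel of finite length, so $H^1(F) = 0$.
In the exact sequence
$$H^0(Y_\p,F) \to H^0(Y_\p \setminus E,F) \to H^1_E(F) \to H^1(Y_\p,F) = 0,$$
the first map is the identity of $M_\p$.
Thus $H^1_E(F) = 0$.
Reflexive sheaves on $Y_\p$ are CM, so $\mathrm{R}\sHom(F^\vee,\cO) = F$.
Hence $H^1(F^\vee) = 0$ by (\ref{local duality}).

Finally, generators of $N$ give a map $(F^\vee)^{m} \to \cH$ with cokernel of finite length.
Therefore $H^1(\cH) = 0$.
\end{proof}

\begin{Theorem} \label{vanishing}
We have $H^i(Y,\cH) = 0$ for $i \geq 2$.
If $\Hom_R(M,N)$ is CM, then also $H^1(Y,\cH) = 0$ and $\cH$ is CM.
\end{Theorem}

\begin{proof}
The case $i \geq 3$ follows from the dimension of the fibres.

Let $\Phi \subset Y$ be a finite set of closed points outside which $\cH$ is CM, and put $Y^\circ := Y \setminus \Phi$.
By Lemma \ref{surface}, there is a finite set $\Xi \subset X$ of closed points that contains $\pi(\Phi)$, the points $\pi(D_p)$, and the supports of $H^1(Y,\cH)$ and $H^2(Y,\cH)$.
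Put $E := \pi^{-1}(\Xi)$.

The two-dimensional components of $E$ are exactly the $D_p$.
So for a reflexive sheaf $G$, the local cohomology sheaves along $E$ satisfy
\begin{equation} \label{polar}
\underline{H}^0_E(G) = 0, \qquad \underline{H}^1_E(G) = j_*j^*G/G.
\end{equation}

(i) We first claim that
$$H^1_E(Y^\circ,\cH) = 0 \qquad \text{and} \qquad H^1_E(Y^\circ,\cH^\vee) = 0.$$
We have $j_*j^*\cH = \sHom(T(M),j_*j^*T(N))$.
Thus $j_*j^*\cH/\cH$ embeds in $\sHom(T(M),\cK(N))$.
By (\ref{polar}) and Lemma \ref{key},
$$H^1_E(Y^\circ,\cH) = H^0(Y^\circ, j_*j^*\cH/\cH) \subseteq \Hom_{Y^\circ}(T(M),\cK(N)) = 0.$$
The trace pairing identifies $\cH^\vee$ with $\sHom(T(N),T(M))$, since both sheaves are reflexive and the pairing is perfect in codimension one.
So the second equality follows by exchanging $M$ and $N$.

(ii) We next claim that $H^2(Y,\cH) = 0$.
Put $\cK := j_*j^*\cO_Y/\cO_Y$.
By (\ref{local duality}) at the points of $\Xi$, and by (\ref{polar}), the Matlis dual of $H^2(Y,\cH)$ is
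$$\Ext^1_E(\cH,\cO_Y) = \Hom_Y(\cH,\cK).$$
Since $Y$ is normal, $\cK$ has no nonzero sections supported on $\Phi$.
Therefore
$$\Hom_Y(\cH,\cK) \subseteq \Hom_{Y^\circ}(\cH,\cK)
\stackrel{(a)}{=} \Ext^1_E(\cH|_{Y^\circ},\cO_{Y^\circ})
\stackrel{(b)}{=} H^1_E(Y^\circ,\cH^\vee)
\stackrel{(c)}{=} 0.$$
Here $(a)$ is (\ref{polar}), $(b)$ holds because $\cH$ is CM on the Gorenstein variety $Y^\circ$, and $(c)$ is Claim (i).

(iii) Now suppose that $\Hom_R(M,N)$ is CM.
The higher direct images of $\cH$ vanish on $X \setminus \Xi$, and $X$ is affine.
Hence
$$H^1(Y \setminus E,\cH) = H^1(X \setminus \Xi,\pi_*\cH) = H^2_\Xi(\Hom_R(M,N)) = 0.$$
By Claim (i) and the exact sequence
$$H^1_E(Y^\circ,\cH) \to H^1(Y^\circ,\cH) \to H^1(Y \setminus E,\cH),$$
we obtain $H^1(Y^\circ,\cH) = 0$.
Now consider
$$H^1_\Phi(\cH) \to H^1(Y,\cH) \to H^1(Y^\circ,\cH) \to H^2_\Phi(\cH) \to H^2(Y,\cH).$$
The first term vanishes since $\cH$ is reflexive, and the last vanishes by Claim (ii).
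It follows that $H^1(Y,\cH) = 0$ and $H^2_\Phi(\cH) = 0$.
The second equality shows that $\cH$ has depth three at the points of $\Phi$.
\end{proof}

\section{Proof of main theorem}

Let $A = \End_R(M)$ be an NCCR, and put $T := T(M)$ and $\cA := \sEnd_Y(T)$.
By Corollary \ref{functor} and Theorem \ref{vanishing}, $\cA$ is CM and $\RG(Y,\cA) = A$.
This proves Theorem \ref{main}.1.
The remaining parts follow from a version of the indecomposability argument of \cite{BKR}.
It applies equally to left and right modules.

\begin{Theorem} \label{equivalence} \
\begin{enumerate}
 \item For each closed point $y \in Y$, the algebra $\cA_y = \End(T_y)$ is an NCCR of $\cO_{Y,y}$.
 \item $\RG: D^b(\coh \cA) \to D^b(\fmod A)$ is an equivalence.
 \item If $Y$ is smooth, then $T$ is a tilting bundle.
\end{enumerate}
\end{Theorem}

\begin{proof}
Since $A$ has finite global dimension, $\RG$ has a left adjoint
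$$L := \cA \otimes^{\mathrm{L}}_A - : D^b(\fmod A) \to D^b(\coh \cA).$$
Its image lies in the thick subcategory generated by $\cA$.
The unit is an isomorphism because $\RG(\cA) = A$, so $L$ is fully faithful.

The trace pairing gives a bimodule isomorphism $\cA \cong \sHom_Y(\cA,\cO_Y)$.
As $\cA$ is CM and $Y$ is Gorenstein, the right side equals $\mathrm{R}\sHom_Y(\cA,\cO_Y)$.
So by adjunction and (\ref{duality}), each $G \in D^b(\coh \cA)$ satisfies
\begin{equation} \label{CY}
\RHom_{\cA}(G,\cA) \cong \RHom_Y(G,\cO_Y) \cong \RHom_R(\RG(G),R).
\end{equation}

Complete the counit to a triangle
$$L\RG(G) \to G \to G' \to L\RG(G)[1].$$
Then $\RG(G') = 0$.
By (\ref{CY}), there are no nonzero maps from $G'$ to the image of $L$.
Thus the triangle splits:
\begin{equation} \label{split}
G \cong L\RG(G) \oplus G'.
\end{equation}

(1) Let $V$ be a simple $\cA_y$-module, regarded as a sheaf supported at $y$.
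It is indecomposable in $D^b(\coh \cA)$, and $\RG(V) \neq 0$.
By (\ref{split}), $V \cong L\RG(V)$.
In particular, $V$ has finite projective dimension over $\cA_y$.
Since $\cA_y$ is module-finite over a noetherian local ring, its global dimension is finite.
We have already seen that it is CM.

(2) It remains to show that $G' = 0$ for every $G$.
If $G' \neq 0$, then its top cohomology sheaf has a simple quotient $V$ supported at a closed point.
This gives a nonzero map from $G'$ to a shift of $V$.
But $V$ lies in the image of $L$ by the proof of (1), a contradiction.

(3) If $Y$ is smooth, then the CM sheaf $\cA$ is locally free.
A reflexive module over a regular local ring is free when its endomorphism ring is free \cite[Theorem 4.4]{AG}.
So $T$ is a vector bundle, and $\Ext^i(T,T) = H^i(Y,\cA) = 0$ for $i > 0$.
The functors $T \otimes -$ and $\sHom(T,-)$ identify $\coh Y$ with the categories of coherent left and right $\cA$-modules.
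Now apply (2).
\end{proof}

We deduce the McKay correspondence in the setting of \cite{BKR}, for arbitrary crepant resolutions.
A \textit{$G$-constellation} on a $G$-variety is an equivariant coherent sheaf with finite support whose global sections form the regular representation.

\begin{Corollary} \label{mckay}
Let $G$ be a finite group, of order invertible in $k$, acting faithfully on a smooth quasiprojective threefold $W$.
Suppose that each stabilizer acts on the tangent space through $\operatorname{SL}_3$.
Then every crepant resolution $\pi: Y \to W/G$ carries a flat family of $G$-constellations whose Fourier--Mukai transform is an equivalence
$$D^b(\coh Y) \cong D^b(\coh^G W).$$
\end{Corollary}

\begin{proof}
Let $M$ be the direct image of $\cO_W$ on $W/G$.
There are no pseudoreflections, so by Auslander's theorem $\sEnd(M)$ is the skew group algebra $M \rtimes G$.
It is an NCCR over each affine open set, and its coherent modules are the $G$-equivariant coherent sheaves on $W$.

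By Remark \ref{local}, the lifts of $M$ over affine open sets glue to a sheaf $T$ on $Y$.
It is a vector bundle by Theorem \ref{equivalence}.3, and $M \rtimes G$ acts on it by Corollary \ref{functor}.
Thus $T$ is a family of equivariant sheaves on $W$, flat over $Y$.
Its isotypic components have constant rank, so each fibre is the regular representation, as the generic fibre is.

The Fourier--Mukai transform is $\mathrm{R}\pi_*(T \otimes -)$.
The unit and counit of the adjunction with its left adjoint are isomorphisms over each affine open subset of $W/G$, by Theorem \ref{equivalence}.
Hence they are isomorphisms.
\end{proof}

\section{Dimer algebras}

In this section $k = \mathbb{C}$.
Let $Q$ be a dimer quiver on a torus whose dimer algebra $A$ is cancellative; see \cite{Be} for the definitions.
We use the following facts \cite{Br, Bo, IU1}.
\begin{itemize}
 \item The center $R$ of $A$ is the toric ring of the cone over $\Delta \times \{1\}$, for a lattice polygon $\Delta$.
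 \item For a fixed vertex $0$, the modules $M_i := e_iAe_0$ are reflexive of rank one, and $A = \End_R(\oplus_i M_i)$ is an NCCR.
 \item Each cycle of $Q$ acts by a character in $R$. Each unit cycle acts by the character $\sigma$ that takes the value $1$ on $\Delta \times \{1\}$.
\end{itemize}
A perfect matching $x$ has \textit{class} $v \in \Delta$ if, for each cycle $c$, the number of arrows of $c$ that lie in $x$ equals the pairing of the character $c$ with $(v,1)$.

Let $\Sigma$ be a polyhedral subdivision of $\Delta$ whose vertices are lattice points.
Its toric variety $Y_\Sigma$ is a crepant model of $\Spec R$.
Denote by $D_v$ the toric divisor of a vertex $v$, and put $L_i := T(M_i)$.
By Corollary \ref{functor}, $T = \oplus_i L_i$ is the sheaf of Theorem \ref{main}.

\begin{Theorem} \label{dimer}
There are perfect matchings $x_v$, one of class $v$ for each vertex $v$ of $\Sigma$, with the following properties.
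\begin{enumerate}
 \item Each arrow $a: i \to i'$ acts by a map $L_i \to L_{i'}$ whose divisor is
 $$\sum_{v \, : \, a \in x_v} D_v.$$
 \item Let $\Delta'$ be a polygon of $\Sigma$, with affine chart $U$. Then the sum of rank one modules $\Gamma(U,T)$ gives an NCCR of $\cO(U)$. An arrow is invertible on $U$ if and only if it lies in no $x_v$ with $v \in \Delta'$.
 \item If $\Sigma$ is a triangulation, regular or not, then the $L_i$ define a tilting sum of line bundles, with endomorphism ring $A$, on the smooth toric stack of $\Sigma$. If $\Sigma$ is unimodular, this stack is $Y_\Sigma$.
\end{enumerate}
\end{Theorem}

\begin{proof}
(1) An arrow $a$ acts by a nonzero map of rank one reflexive sheaves, and so has an effective divisor $\dv(a)$.
These divisors add under composition.
Around a unit cycle they sum to $\dv(\sigma) = \sum_v D_v$.
Hence exactly one arrow of each unit cycle vanishes along $D_v$, it vanishes to order one, and no arrow vanishes along any other divisor.
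Let $x_v$ be the set of arrows that vanish along $D_v$. It is a perfect matching.
It has class $v$, since the order of a character along $D_v$ is its pairing with $(v,1)$.

(2) The stalks of $\cA$ at closed points are NCCRs, and so have global dimension three \cite[Lemma 4.2]{V2}.
Thus $\Gamma(U,\cA)$ is an NCCR.
The second statement follows from (1).

(3) Let $q: \mathcal{Y} \to Y_\Sigma$ be the map from the stack to its coarse space. It is an isomorphism in codimension one.
Hence $L_i = q_*\mathcal{L}_i$ for line bundles $\mathcal{L}_i$, and $\cA = q_*\sEnd(\mathcal{L})$ with $\mathcal{L} := \oplus_i \mathcal{L}_i$.

Over the chart $U$ of a triangle we have $\mathcal{Y} = [\Spec S/G]$, where $S = \mathbb{C}[t_1,t_2,t_3]$ and $G \subset \operatorname{SL}_3$ is abelian.
The module $N := \Gamma(U,T)$ is a sum of isotypic components of $S$, so $\End_{S^G}(N \oplus S)$ is CM.
A module that gives an NCCR is maximal among reflexive modules with CM endomorphism ring \cite[Proposition 4.5]{IW1}.
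By (2), it follows that $\add N = \add S$.

Thus $\mathcal{L}$ is a projective generator over each chart, and $q_*\sHom(\mathcal{L},-)$ is an equivalence from $\coh \mathcal{Y}$ to coherent right $\cA$-modules.
Now apply Theorem \ref{main}.
\end{proof}

In Cox coordinates, Theorem \ref{dimer}.1 is the labeling of arrows used in \cite{Be}, with $\mathcal{P}_0 = \{x_v\}$.
Part (2) is a form of Higgsing.
For a single subpolygon it was known from \cite{G, IU1}.
Here one set of matchings serves all the polygons of an arbitrary subdivision at once.

\begin{Example}
Suppose $\Sigma$ is a unimodular triangulation. Then the matchings can be computed directly.

The contracted divisors are the smooth projective surfaces $D_p$ with $p$ an interior vertex.
Choose any ample class $h_p$ on each, and for a neighbor $v$ of $p$ let $w_{pv} > 0$ be the $h_p$-degree of the curve $D_p \cap D_v$.
Write $L_i = \cO(\sum_v f_i(v)D_v)$.
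The boundary values of $f_i$ are those of $F(M_i)$.
Since $\sum_v D_v$ is principal, the interior values form the largest integer solution of
$$\sum_{v} w_{pv}\left( f_i(v) - f_i(p) \right) \geq 0 \qquad \text{for all interior } p.$$

To find this solution, set every interior value equal to the largest boundary value.
Then repeatedly subtract $1$ at any vertex where the inequality fails.
No step takes the function below the largest solution, so the process stops at that solution.
This is the least action principle for sandpiles \cite{FLP}.
If the $h_p$ are restrictions of one ample class on $Y_\Sigma$, then $w_{pv} = w_{vp}$ for adjacent interior vertices.
That symmetry is never used.
\end{Example}

\begin{Remark} \label{four}
Theorem \ref{main} fails in dimension four.
There is a three-dimensional lattice polytope $P$ whose Gorenstein toric ring has no NCCR given by a sum of rank one modules; see \cite{SV1}.
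Place $P$ inside a lattice simplex, and subdivide the simplex so that $P$ is a cell.
This gives a crepant model $Y$ of an abelian quotient $\mathbb{C}^4/G$.

The skew group algebra is an NCCR of $\mathbb{C}^4/G$.
If it had a lift $T$ as in Theorem \ref{main}, then its idempotents would split $T$ into sheaves of rank one.
Restricting $T$ to the chart of $P$ would contradict the choice of $P$.
\end{Remark}

\end{document}
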